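\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theor]{Remark}
\newtheorem{Example}[theor]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\Rae}{\RR_{\mathrm{an},\exp}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
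\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Reel}{Re}

\begin{document}
\title{Uniform definability of period maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bakker, Klingler and Tsimerman showed that the period map of a polarized variation of integral Hodge structure is definable in $\Rae$. We show that the branches of period maps are definable uniformly in both the variety and the variation.

$1)$ Given an algebraic family of smooth quasi-projective varieties, one formula of $\Rae$ defines the branches of the period maps of all polarized complex variations of a given type on all the fibers. The monodromy is arbitrary, the fibers may degenerate, and admissible mixed variations are allowed.

$2)$ The pure variations on the fibers are parametrized by a definable set, which carries a definable universal period map.

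$3)$ Both results come from a necessary and sufficient condition, in terms of growth and monodromy, for a collection of multivalued holomorphic functions of bounded rank to be uniformly definable in some o-minimal structure.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Period maps and o-minimality}
Let $S$ be a smooth complex quasi-projective variety. By \cite[Theor.~1.3]{BKT}, the period map $S\to\Gamma\backslash D$ of a polarized variation of integral Hodge structure is definable in the o-minimal structure $\Rae$. The proof has an analytic half: the branches of the lifted period map $\tilde S\to D$ are definable. It also has an arithmetic half: each branch takes its values in finitely many Siegel sets \cite[Theor.~1.5]{BKT}.

The theorem was extended to admissible mixed variations in \cite{BBKT}. Bakker and Mullane \cite{BM} extended its analytic half to regular flat connections whose local monodromies have eigenvalues of modulus one, and Esnault and Kerz \cite{EK} proved the converse. Binyamini \cite{Bin} showed that integral period maps are definable in an effectively o-minimal reduct of $\Rae$.

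Each of these results concerns one flat bundle on one variety. They apply to a family of flat bundles on the fibers of a morphism $\cS\to B$ when these come from a flat bundle on $\cS$. Complex variations of Hodge structure, however, have continuous moduli along which the monodromy changes. The Schwarz maps onto hyperbolic triangles are period maps on $\CC\setminus\{0,1\}$ depending on three real angles, and their monodromy is rarely discrete. The developing maps of the hyperbolic metrics in a degenerating family of curves are period maps whose monodromy leaves every compact subset of the character variety. We prove that all such maps are tame simultaneously.

\subsection{Moderate geometry of period maps in families}\label{setup}
A \emph{pure variation} on $S$ is a polarized complex variation of Hodge structure. It consists of a flat bundle $(\VV,\nabla)$, a flat hermitian form $Q$, and a filtration by holomorphic subbundles $F^p$ with $\nabla F^p\subset F^{p-1}\otimes\Omega^1_S$. The form $Q$ is non-degenerate on each $F^p$, and $(-1)^pQ$ is positive definite on $F^p\cap(F^{p+1})^\perp$. There is no lattice, and no assumption on the local monodromy.

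A \emph{mixed variation} is a flat bundle with a flat filtration $W$ and a Griffiths transverse holomorphic filtration $F$ which induces a polarizable pure variation on each $\Gr^W_k$. We impose one condition at infinity. After pull-back to any smooth algebraic curve, $F$ must extend to Deligne's extension (the eigenvalues of whose residues have real part in $[0,1)$) with $\Gr_F\Gr^W$ locally free. Admissible variations in the sense of \cite{SZ,Ka} satisfy this condition. Indeed it is part of their definition after a local cyclic cover making the monodromy unipotent, and it descends by taking invariants.

In both cases, any flat frame on the universal cover yields a \emph{period map} $\Phi:\tilde S\to\check D$ to a flag variety $\check D$ of $V=\CC^r$.

``Definable'' means definable in $\Rae$ with real parameters, unless another structure is named. A \emph{definable family} is the collection of fibers of a definable set over a definable parameter set. A collection of sets, or of maps identified with their graphs, is \emph{uniformly definable} if it is contained in a definable family. A \emph{multivalued map} on $S$ is a holomorphic map $f$ on $\tilde S$. Its \emph{branches} on a connected open set $U\subset S$ are its composites with the continuous sections $U\to\tilde S$.

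Fix a smooth morphism $\cS\to B$ of complex quasi-projective varieties with connected fibers $S_b$. Neither the morphism nor $B$ is assumed proper.

\begin{defi}
A collection of multivalued maps from fibers $S_b$ to a fixed quasi-projective manifold is \emph{uniformly tame} if, for every uniformly definable collection of connected open subsets of the fibers, the branches of the maps on these subsets are uniformly definable.
\end{defi}

\begin{theor}\label{main}
For every flag variety $\check D$, the period maps $\tilde S_b\to\check D$ of all pure and all mixed variations on all the fibers $S_b$ form a uniformly tame collection.
\end{theor}

In the pure case the period maps form exactly a definable family. By Hardt's theorem, $B$ is a finite union of semi-algebraic sets $B'$ over which there is a semi-algebraic family of homeomorphisms $\tau_b:S_0\to S_b$ from a fixed fiber. The open stars of a triangulation cover $S_0$ by finitely many contractible semi-algebraic open sets $U_i$. Fix one $B'$ and a lift of each $U_i$ to $\tilde S_0$. Fix also a period domain $D\subset\check D$ for the group $G=U(V,Q)$.

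A \emph{marked variation} is a triple $(b,\rho,\Phi)$ with $b\in B'$ and $\rho\in\Hom(\pi_1(S_0),G)$, where $\Phi:\tilde S_0\to D$ is $\rho$-equivariant, and is holomorphic and horizontal for the complex structure of $S_b$.

\begin{theor}\label{moduli}
There are a definable set $\cM$ and a bijection $\mu\mapsto(b_\mu,\rho_\mu,\Phi_\mu)$ from $\cM$ to the set of marked variations with the following properties. The maps $\mu\mapsto b_\mu$ and $\mu\mapsto\rho_\mu$ are definable, and so is the universal period map
\[
\cM\times\coprod_iU_i\longrightarrow D,\qquad(\mu,x)\longmapsto\Phi_\mu(x).
\]
\end{theor}

\begin{Example}\label{collar}
For $\epsilon>0$, the function $t^{i\epsilon}$ is a period map from the annulus $1<|t|<e^{\pi/\epsilon}$ to the upper half-plane. It describes a hyperbolic curve near a short geodesic. Its monodromy is multiplication by $e^{-2\pi\epsilon}$, which is not of modulus one, and on the slit plane $t^{i\epsilon}$ is not definable in any o-minimal structure. On the slit annuli it is definable uniformly in $\epsilon$, because $\epsilon\log|t|$ stays bounded.
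\end{Example}

\subsection{A criterion for uniform tameness}
The main step towards Theorem~\ref{main} is to determine exactly when uniform tameness holds, with no Hodge-theoretic hypothesis.

Let $\Sigma\subset\CC$ be finite, and put $X=\CC\setminus\Sigma$ and $\delta(z)=\dist(z,\Sigma)$. The \emph{length} of a path $\gamma$ in $X$ is $\ell(\gamma)=\int_\gamma|dz|/\delta(z)$. The \emph{punctures} are the points $a\in\Sigma$ and $\infty$, with local coordinates $t=z-a$ and $t=1/z$. For a multivalued function $f$, let $E_f$ be the span of its translates under the fundamental group. The \emph{rank} of $f$ is $\dim E_f$.

\begin{defi}
Let $K>0$. A multivalued function $f$ of finite rank on $X$ is \emph{$K$-moderate} if the following hold.
\begin{itemize}
\item[(M1)] Every branch of $f$ on a sector at a puncture is $O(|t|^{-K})$ as $t\to0$.
\item[(M2)] For every loop $\gamma$, each eigenvalue $\zeta$ of its monodromy on $E_f$ satisfies $\bigl|\log|\zeta|\bigr|\le K\ell(\gamma)$.
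\item[(M3)] If $\gamma$ goes once around an annulus $\{R^-<|z-a|<R^+\}\subset X$, these eigenvalues satisfy $\bigl|\log|\zeta|\bigr|\le K/\log(R^+/R^-)$.
\end{itemize}
\end{defi}

Let $f$ be a multivalued map on the complement $S$ of a hypersurface in $\CC^n$. A \emph{restriction of $f$ to a line} is obtained from an affine embedding $\iota:\CC\to\CC^n$ with $X=\iota^{-1}(S)\neq\emptyset$, by composing $f$ with any lift $\tilde X\to\tilde S$ of $\iota$.

\begin{theor}\label{criterion}
Let $\cC$ be a collection of multivalued functions of bounded rank on complements of hypersurfaces of bounded degree in $\CC^n$. The following are equivalent.
\begin{itemize}
\item[(a)] $\cC$ is uniformly tame in $\Rae$.
\item[(b)] $\cC$ is uniformly tame in some o-minimal expansion of the real field.
\item[(c)] For some $K$, all restrictions to lines of members of $\cC$ are $K$-moderate.
\end{itemize}
\end{theor}

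For a single function of one variable, (c) says that the singularities are regular and that the local monodromies have eigenvalues of modulus one. So Theorem~\ref{criterion} is a version in families of the criterion of \cite{BM,EK}. Note that (c) bounds only exponents. The constants in (M1) and the monodromy matrices may be unbounded, and the singular points may collide.

\subsection{Hodge loci and arithmetic quotients}
We keep the notation of \S\ref{setup}.

\begin{cor}\label{cor}
\begin{itemize}
\item[(1)] The set of pairs $(b,\rho)$ which extend to a marked variation is definable. In particular, the locus of $b\in B'$ where a given $\rho$ underlies such a variation has a number of connected components bounded independently of $\rho$.
\item[(2)] Let $Y$ run through a semi-algebraic family of subsets of $\check D$. Let $\varphi$ run through the branches on the sets $\tau_b(U_i)$ of the period maps of all pure or mixed variations. Then the sets $\varphi^{-1}(Y)$ fall into finitely many homeomorphism types.
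\item[(3)] Let $\Gamma\backslash D_0$ be a connected Hodge variety, with $\Gamma$ torsion-free and the definable structure of \cite{BKT}. Let $\mathfrak F\subset D_0$ be a finite union of semi-algebraic Siegel sets. The period maps $S_b\to\Gamma\backslash D_0$, $b\in B'$, which lift on each $\tau_b(U_i)$ to a holomorphic map into $\mathfrak F$ form a definable family.
\end{itemize}
\end{cor}

Part (2) applies to the loci where a flat tensor of given degree, with arbitrary complex coefficients, lies in $F^p$. By \cite[Theor.~1.5]{BKT}, every period map to $\Gamma\backslash D_0$ belongs to one of the families in (3), which gives back \cite[Theor.~1.3]{BKT}. We do not reprove that statement on Siegel sets, and we do not claim that one $\mathfrak F$ serves for all $b$.

\subsection{Method and related work}
To prove Theorem~\ref{criterion} we construct a metric of bounded total curvature on the flat bundle attached to $f$. Potential theory then bounds the coefficients of the differential equation of $f$ at every scale. We solve this equation on a bounded number of discs and annuli, and (M3) keeps the exponentials in the range of Example~\ref{collar}. An argument with jets passes from lines to any dimension. The only input from Hodge theory is Griffiths' curvature formula and the resulting Schwarz lemma. We use neither the nilpotent orbit theorem nor the $SL_2$-orbit theorem.

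Several ideas come from elsewhere. The Schwarz lemma is used to control monodromy by Borel \cite[(4.5)]{Schmid} and Deligne \cite{Del}, and on the collars of degenerating curves by Engel and Tayou \cite{ET}. Scalar equations with bounded coefficients, and annuli separating clusters of singular points, are used in \cite{NY,BNY} to count zeros. The first of these papers assumes bounded residues and a spectral condition, and the second treats isomonodromic families. Collisions of singular points can make the number of zeros unbounded \cite{BY}. Our coordinates on annuli are familiar from complex cells \cite{BN}, and the normal form in the appendix is of Poincar\'e--Dulac type.

\section{Preliminaries}

\subsection{Definable families}
We refer to \cite{VDD} for o-minimality and to \cite{VdM} for $\Rae$. A fixed first-order construction, applied to a bounded number of members of uniformly definable collections, gives a uniformly definable collection. By cell decomposition, the members of such a collection have a bounded number of connected components, and these components are uniformly definable. The next two lemmas hold in any o-minimal expansion of the real field.

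\begin{lem}\label{patch}
Let $\cC$ be a collection of multivalued maps. Suppose that the domain $S$ of each $f\in\cC$ contains a bounded number of connected, simply connected open sets $\Omega_j$ with dense union, and that all branches of all $f$ on these sets are uniformly definable. Then $\cC$ is uniformly tame.
\end{lem}

\begin{proof}
Let $g$ be a branch of $f$ on $U$, where $U$ varies in a uniformly definable collection. The sets $U\cap\Omega_j$ have a bounded number of components, and on each of them $g$ agrees with a branch on $\Omega_j$. By continuity, the graph of $g$ is the part over $U$ of the closure of the union of these pieces.
\end{proof}

In particular, to prove uniform tameness we may shrink each $S$ to a dense Zariski open subset varying in an algebraic family.

\begin{lem}\label{lines}
Let $\cC$ be a collection of multivalued maps from complements of hypersurfaces of bounded degree in $\CC^n$ to a quasi-projective manifold $Y$. Then $\cC$ is uniformly tame if and only if the collection of its restrictions to lines is.
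\end{lem}

\begin{proof}
Suppose $\cC$ is uniformly tame. Cover each $S$ by a bounded number of contractible, uniformly semi-algebraic open sets, as in \S\ref{setup}. Decompose their preimages in a line into cells, and apply Lemma~\ref{patch} to the open cells.

Conversely, let $f\in\cC$ have domain $S$ and choose $x\in S$. Let $\Omega$ be the set of $y$ such that the segment $[x,y]$ lies in $S$. It is open, star-shaped and uniformly semi-algebraic. It is dense, since it meets each complex line through $x$ in the complement of finitely many half-lines.

Let $g$ be a branch of $f$ on $\Omega$. For $v\ne0$, the map $g_v(t)=g(x+tv)$ is defined on the star-shaped set $\Omega_v=\{t: x+tv\in\Omega\}$. By hypothesis all the $g_v$ lie in one definable family $\cG$. We may assume that every member of $\cG$ is a holomorphic map from an open neighborhood of $0$ to $Y$, since this is a first-order condition.

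There is an $N$ such that two members of $\cG$ with the same $N$-jet at $0$ have the same germ. To see this, cover $Y$ by finitely many affine open sets and consider one coordinate of the difference of two members. If it vanishes at $0$ to a finite order $k\ge1$, then one of its fibers has at least $k$ isolated points. These fibers are uniformly definable, so $k$ is bounded.

Let $j$ be the $N$-jet of $g$ at $x$. It determines the $N$-jet of $g_v$ polynomially in $v$. For $x+v\in\Omega$, the point $g(x+v)$ is the value at $1$ of the unique map in $\cG$ with domain $\Omega_v$ and with that $N$-jet. This defines $g$ by a fixed formula with parameters $S$, $x$ and $j$. Now apply Lemma~\ref{patch}.
\end{proof}

\begin{lem}\label{exp}
For each $C$, the exponential is definable on the set of $r\times r$ complex matrices whose eigenvalues $\beta$ satisfy $|\Ima\beta|\le C$.
\end{lem}

\begin{proof}
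The eigenvalues $\beta$ and spectral projectors $\Pi_\beta$ of a matrix $L$ depend semi-algebraically on $L$, and $e^L=\sum_\beta e^\beta\,\Pi_\beta\sum_{k<r}(L-\beta)^k/k!$. The scalar exponential is definable on horizontal strips.
\end{proof}

\subsection{The punctured plane}
Let $X=\CC\setminus\Sigma$ with $2\le|\Sigma|\le m$. For $z\in X$ and $0<\eta\le1$, let $\Delta_\eta(z)\subset X$ be the open disc of center $z$ and radius $\eta\,\delta(z)$. For each non-empty $T\subset\Sigma$ choose $a_T\in T$ and put
\[
R^-_T=2\diam T,\qquad R^+_T=\tfrac1{10}\dist(a_T,\Sigma\setminus T),\qquad
A^\epsilon_T=\{R_T^-/\epsilon<|z-a_T|<\epsilon R_T^+\}.
\]
We may have $R_T^-=0$ or $R_T^+=\infty$, but not both. We call $A_T=A^1_T$ a \emph{neck} if $R_T^+>16R_T^-$. For the other $T$, the set $A_T^\epsilon$ is empty when $\epsilon\le1/4$.

\begin{lem}\label{necks}
\begin{itemize}
\item[(1)] The necks are pairwise disjoint subsets of $X$, and on $A_T$ we have $\frac12|z-a_T|\le\delta(z)\le|z-a_T|$.
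\item[(2)] For $0<\epsilon\le1/4$, the set $X\setminus\bigcup_TA_T^\epsilon$ is covered by discs $\Delta_{1/8}(z_i)$ centered in it, whose number is bounded in terms of $m$ and $\epsilon$.
\end{itemize}
\end{lem}

\begin{proof}
Let $z\in A_T$ and $d=|z-a_T|$. The points of $T$ are at distance between $d/2$ and $3d/2$ from $z$, and the other points of $\Sigma$ are at distance more than $9d$. This gives the inequalities. It also shows that $T=\{a\in\Sigma:|z-a|\le3\delta(z)\}$ is determined by $z$, which proves (1).

Put $c=100/\epsilon$. Let $z\in X$, and let $a\in\Sigma$ be nearest to $z$. Suppose that no $a'\in\Sigma$ has $|a'-a|/\delta(z)\in[1/c,c]$, and let $T=\{a':|a'-a|<\delta(z)/c\}$. Then $R_T^-\le4\delta(z)/c$ and $R_T^+\ge(c-1)\delta(z)/10$, so $z\in A_T^\epsilon$. The set in (2) is therefore contained in the union, over $a\ne a'$, of the sets
\[
\{z:\ |a-a'|/c\le\delta(z)=|z-a|\le c\,|a-a'|\}.
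\]
The diameter of each of these is at most $2c^2$ times the minimum of $\delta$ on it. This proves (2).
\end{proof}

\begin{lem}\label{potential}
Let $\phi$ be a continuous real function on $X$ with $|\phi|\le C\delta^{-2}$ and $\int_X|\phi|\,dA\le C$, where $dA$ is Lebesgue measure. There is a $C^1$ function $p$ on $X$ whose distributional Laplacian is $\phi$ and which satisfies $|dp|\le3C/\delta$.
\end{lem}

\begin{proof}
Fix $z_0\in X$ and let $p(z)=\frac1{2\pi}\int\log\left|\frac{z-w}{z_0-w}\right|\phi(w)\,dA(w)$. Then $2\pi|dp(z)|\le\int|\phi(w)|\,|z-w|^{-1}dA(w)$. The disc $\Delta_{1/2}(z)$ contributes at most $4\pi C/\delta(z)$ to this integral, and its complement at most $2C/\delta(z)$.
\end{proof}

\section{Proof of Theorem~\ref{criterion}}

Clearly (a) implies (b). By Lemma~\ref{lines} we may assume $n=1$. So our functions have rank at most $r$ and live on sets $X=\CC\setminus\Sigma$ with $|\Sigma|\le m$.

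\subsection{Uniformly tame functions are moderate}
Assume (b). If $\Sigma$ is empty, only (M1) needs proof, and we may add a point to $\Sigma$. Each $g\in E_f$ is a linear combination of at most $r$ translates of $f$. Hence the branches of all such $g$ on discs and slit annuli are uniformly definable.

In particular there is a $q$ such that the non-constant branches on discs take each value at most $q$ times. By Cartwright's theorem \cite[Ch.~2]{Hay}, a $q$-valent function $\sum c_kt^k$ on the unit disc is bounded on $|t|\le1/2$ by $C(q)\max_{k\le q}|c_k|$. With Cauchy's estimates we get a uniform $C\ge1$ such that
\[
\sup_{\Delta_{1/2}(z)}|g|\le C\sup_{\Delta_{1/4}(z)}|g|.
\]
For $z\in\tilde X$, let $\|g\|_z$ be the supremum on the right. If $z'$ lies in the closure of $\Delta_{1/8}(z)$, then $\Delta_{1/4}(z')\subset\Delta_{1/2}(z)$, so $\|g\|_{z'}\le C\|g\|_z$. A path from $z$ which leaves $\Delta_{1/8}(z)$ has length at least $1/9$. Therefore $\|g\|_{z'}\le C^{9\ell+1}\|g\|_z$ whenever $z$ and $z'$ are joined in $\tilde X$ by a path of length $\ell$. Paths running into a puncture give (M1). The positive and negative powers of a loop, applied to an eigenvector, give (M2).

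For (M3) we may assume that the annulus is relatively compact in $X$. Put $t=z-a$ and $\zeta=e^{2\pi i\beta}$. An eigenvector for $\zeta$ has the form $g=t^\beta g_0(t)$ with $g_0$ single-valued on the annulus. On a circle without zeros of $g_0$, the mean value of $tg_0'/g_0$ is an integer. Since $g'/g$ is locally integrable, Fubini's theorem gives
\[
\Ima\beta\cdot\log\frac{R^+}{R^-}=\frac1{2\pi}\int_{-\pi}^{\pi}\left(\int_{R^-}^{R^+}\Ima\frac{tg'}{g}\ \frac{d|t|}{|t|}\right)d\arg t .
\]
On a radial segment without zeros, the inner integral is the increment of $\arg g$. This increment is uniformly bounded, because the subset of the segment where $g$ is real has a bounded number of components. As $\log|\zeta|=-2\pi\Ima\beta$, we obtain (M3). Thus (b) implies (c).

\subsection{A Lipschitz norm}
For the rest of this section $f$ is $K$-moderate. Adding points to $\Sigma$ preserves this property, so we assume $|\Sigma|\ge2$. We may also assume that the rank of $f$ is exactly $r\ge1$. The words \emph{bounded} and \emph{comparable}, the symbol $\ll$ and the letter $C$ refer to constants depending only on $m$, $r$ and $K$. The letter $c$ and the symbol $O(\cdot)$ refer to constants which may depend on $f$.

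Evaluation defines an equivariant holomorphic map $s:\tilde X\to E_f^*$. We view it as a section of a flat bundle $\VV$ of rank $r$ on $X$. The monodromy $\rho$ of $\VV$ satisfies (M2), and the coordinates of $s$ in a flat frame form a basis of $E_f$.

A norm on a flat bundle is \emph{Lipschitz} if parallel transport along any path $\gamma$ has operator norm at most $e^{C\ell(\gamma)}$.

\begin{lem}\label{lipschitz}
The bundle $\VV$ has a Lipschitz norm.
\end{lem}

\begin{proof}
Fix $z_0\in X$ and a norm $|\cdot|$ on $\VV_{z_0}$. We claim that loops at $z_0$ satisfy
\begin{equation}\label{growth}
|\rho(\gamma)|\le c\,e^{(2K+1)\ell(\gamma)}.
\end{equation}
Put $\rho$ in block triangular form with irreducible diagonal blocks $\rho_i$. By Burnside's theorem, the entries of $\rho_i(\gamma)$ are fixed linear combinations of the traces of $\rho_i(\gamma\gamma')$, with $\gamma'$ in a finite set. So (M2) gives $|\rho_i(\gamma)|\le c\,e^{K\ell(\gamma)}$.

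Let $X_0\ni z_0$ be the compact complement of small discs around the punctures. Radial retraction onto $X_0$ at most doubles lengths. Retract $\gamma$, cut it into $k\le2\ell(\gamma)+1$ arcs of length at most $1$, and join the cut points to $z_0$ by paths of length at most $c$. This writes $\gamma=\gamma_1\cdots\gamma_k$, where the $\gamma_j$ lie in a fixed finite subset of $\pi_1(X,z_0)$ and each product $\gamma_i\cdots\gamma_j$ is represented by a loop of length at most $j-i+c$.

Split each $\rho(\gamma_j)$ into its block diagonal and strictly triangular parts, and expand the product. A non-zero term has fewer than $r$ strictly triangular factors, so there are at most $(k+1)^r$ such terms. Applying the bound on the $\rho_i$ to each run of diagonal factors shows that each term has norm at most $c\,e^{Kk}$. This proves \eqref{growth}.

We remove the constant $c$ by the device of Rota and Strang \cite{RS}. For $v\in\VV_z$ put
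\[
\|v\|=\sup_\gamma e^{-(2K+1)\ell(\gamma)}|P_\gamma v|,
\]
where $\gamma$ runs through the paths from $z$ to $z_0$ and $P_\gamma$ is parallel transport. This is finite by \eqref{growth}. By concatenation of paths it is a Lipschitz norm, with constant $2K+1$.
\end{proof}

\subsection{A metric of bounded total curvature}
Let $h$ be a smooth hermitian metric on a flat bundle over $X$. Let $\kappa$ be the pointwise norm of its Chern curvature, taken with respect to $h$ and $|dz|$. We call $h$ \emph{adapted} if it is Lipschitz, $\kappa\ll\delta^{-2}$ and $\int_X\kappa\,dA\ll1$. The exterior powers of an adapted metric are adapted.

\begin{lem}\label{metric}
The bundle $\VV$ has an adapted metric.
\end{lem}

\begin{proof}
Call a metric $h$ on an open set \emph{regular} if $|\partial^jh(v,v)|\ll\delta^{-j}h(v,v)$ for all local flat sections $v$ and all real partial derivatives $\partial^j$ of order $j\le2$. Computing in a flat frame which is orthonormal at a given point shows that a regular metric is Lipschitz and has $\kappa\ll\delta^{-2}$. Let $\|\cdot\|$ be the norm of Lemma~\ref{lipschitz}. Recall that any norm on $\CC^r$ is comparable to a hermitian one.

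We first construct on each neck $A_T$ a regular metric $h_T$ of curvature zero which is comparable to $\|\cdot\|^2$ on the boundary circles. Put $t=z-a_T$ and $R^\pm=R_T^\pm$. The monodromy $M$ around the neck is a flat automorphism of $\VV$ on the closure of $A_T$ in $X$. The circles $|t|=\mathrm{const}$ have length at most $4\pi$, so $M^{\pm1}$ is bounded for $\|\cdot\|$ at every point.

Choose a half-line from $0$ making an angle at least $\pi/r$ with every eigenvalue of $M$. Use a branch of the logarithm on its complement, with argument in $(-2\pi,2\pi)$, to define $L=\pm\frac1{2\pi i}\log M$. The sign is chosen so that $t^Lv$ is single-valued for every multivalued flat section $v$. Cauchy's integral formula for $\log M$, with Cramer's rule for the resolvent, shows that $L$ is bounded at every point. So the sections $t^Lv$ trivialize $\VV$ holomorphically, and for $v\neq 0$ the function $\log\|t^Lv\|$ is Lipschitz in $\log t$ with bounded constant.

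Suppose $0<R^-<R^+<\infty$. In this trivialization choose constant hermitian forms $h^\pm$ comparable to $\|\cdot\|^2$ on $|t|=R^\pm$. Diagonalize them simultaneously:
\[
h^-=\sum_j|\xi_j|^2,\qquad h^+=\sum_j(R^+/R^-)^{2\alpha_j}|\xi_j|^2 .
\]
The $\alpha_j$ are bounded, by the Lipschitz property and because $R^+/R^->16$. Put
\[
h_T=\sum_j|t/R^-|^{2\alpha_j}|\xi_j|^2 .
\]
This metric has curvature zero. In the local orthonormal coordinates $\eta_j=(t/R^-)^{\alpha_j}\xi_j$, flat sections satisfy
\[
t\,\frac{d\eta_i}{dt}=\alpha_i\eta_i-\sum_jL_{ij}\,(t/R^-)^{\alpha_i-\alpha_j}\eta_j .
\]
The moduli $|L_{ij}|\,|t/R^-|^{\alpha_i-\alpha_j}$ are bounded on both boundary circles and monotone in $|t|$. So the coefficients of this system are bounded, together with their derivatives in $\log t$. Hence $h_T$ is regular. If $R^-=0$ or $R^+=\infty$, take for $h_T$ the constant form attached to the only boundary circle. The same argument applies with all $\alpha_j=0$.

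Now apply Lemma~\ref{necks}(2) with $\epsilon=1/4$, and let $Z=\bigcup_i\Delta_{1/4}(z_i)$. On $\Delta_{1/4}(z_i)$ choose a parallel hermitian metric $h_i$ comparable to $\|\cdot\|^2$. Choose cut-off functions $\chi_i$, equal to $1$ on $\Delta_{1/8}(z_i)$ and supported in $\Delta_{1/4}(z_i)$, and $\chi_T$, equal to $1$ on $A_T^{1/4}$ and supported in $A_T$. We take them non-negative with $|\partial^j\chi|\ll\delta^{-j}$ for $j\le2$. Put
\[
h=\sum_i\chi_ih_i+\sum_T\chi_Th_T .
\]
Near a point outside $Z$, the metric $h$ equals one $h_T$. A point of $Z\cap A_T$ has $|t|\le5R_T^-$ or $|t|\ge3R_T^+/16$, so $h_T$ is comparable to $\|\cdot\|^2$ there. Thus at a point of $Z$ all the metrics in the sum are comparable, and one of the cut-off functions equals $1$. It follows that $h$ is regular on $X$ and that $\kappa=0$ outside $Z$. Since $\int_Z\delta^{-2}dA\ll1$, the metric $h$ is adapted.
\end{proof}

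\subsection{The differential equation has bounded coefficients}

\begin{lem}\label{doubling}
Let $\sigma\neq0$ be a holomorphic section of a flat bundle with an adapted metric $h$. Suppose that its flat coordinates are $O(|t|^{-C})$ on sectors at the punctures. Then $\sigma$ has a bounded number of zeros, and for all $z\in X$
\[
\sup_{\Delta_{1/2}(z)}|\sigma|_h\ll\sup_{\Delta_{1/4}(z)}|\sigma|_h .
\]
\end{lem}

\begin{proof}
The Laplacian of $\log|\sigma|_h$ is at least $-C\kappa$. By Lemma~\ref{potential} there is a function $p$ with $|dp|\ll1/\delta$ such that $\log|\sigma|_h+p$ is subharmonic on $X$. Since $h$ is Lipschitz, this sum is at most $C_1\log|1/t|+O(1)$ at each puncture, with $C_1$ bounded. Therefore
\[
\psi=\log|\sigma|_h+p+C_1\sum_{a\in\Sigma}\log|z-a|
\]
extends to a subharmonic function on $\CC$. At infinity it satisfies $\psi\le C_2\log|z|+O(1)$, with $C_2=(m+1)C_1$.

The Riesz measure of $\psi$ thus has mass at most $C_2$, and each zero of $\sigma$ contributes at least $1$. Moreover, the supremum of $\psi$ on the disc of center $z$ and radius $R$ is a convex function of $\log R$, whose slope is at most $C_2$. So it increases by at most $C_2\log2$ when $R$ is doubled. Finally, $\psi-\log|\sigma|_h$ has bounded oscillation on $\Delta_{1/2}(z)$.
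\end{proof}

For $1\le k\le r$, consider the section
\[
w_k=s\wedge s'\wedge\dots\wedge s^{(k-1)}
\]
of $\bigwedge^k\VV$, where derivatives are taken with respect to $z$ in a flat frame. It is non-zero because the coordinates of $s$ are linearly independent. By (M1) and Cauchy's estimates, Lemma~\ref{doubling} applies to it. In particular $w_r$ has a bounded number of zeros. We add them to $\Sigma$, increase $m$ accordingly, and choose an adapted metric on the new $X$. Then $E_f$ is the solution space of an equation
\begin{equation}\label{ode}
y^{(r)}+e_1y^{(r-1)}+\dots+e_ry=0
\end{equation}
whose coefficients $e_j$ are single-valued and holomorphic on $X$.

\begin{prop}\label{coefficients}
We have $|e_j|\ll\delta^{-j}$ on $X$.
\end{prop}

\begin{proof}
Otherwise $\delta(z)^j|e_j(z)|\to\infty$ for some $j$ along a sequence of pairs $(f,z)$. After affine changes of coordinate we may assume that $z=0$ and $\delta(0)=1$. On the unit disc, identify $\VV$ with $\CC^r$ by a flat frame which is orthonormal at $0$. On $|z|<1/2$ the adapted metric is then comparable to the standard one.

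Divide each $w_k$ by the supremum of its norm on $|z|\le1/4$. By Lemma~\ref{doubling} and Montel's theorem, along a subsequence these maps converge locally uniformly on $|z|<1/2$ to non-zero limits. Fix a basis $l_1,\dots,l_r$ of $(\CC^r)^*$ which is generic for these limits. Then the Wronskians
\[
W_k=\langle l_1\wedge\dots\wedge l_k,w_k\rangle
\]
of $l_1(s),\dots,l_k(s)$, normalized in the same way, have non-zero limits for all $k$.

By Frobenius' factorization, the operator in \eqref{ode} is
\[
(\partial_z-b_r)\cdots(\partial_z-b_1),\qquad b_k=\frac{W_k'}{W_k}-\frac{W_{k-1}'}{W_{k-1}},\quad W_0=1 .
\]
The $b_k$ do not depend on the normalizations. So the $e_j$ converge uniformly on any circle $|z|=R<1/2$ which avoids the zeros of the limits of the $W_k$. By the maximum principle $e_j(0)$ stays bounded, a contradiction.
\end{proof}

\subsection{Moderate functions are uniformly tame}
By Proposition~\ref{coefficients}, $e_j\prod_{a\in\Sigma}(z-a)^r$ is a polynomial of degree at most $mr$. We show that the solutions of \eqref{ode} are uniformly definable on discs and on slit necks.

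\smallskip\noindent\emph{Discs.} Let $z_0\in X$ and $t=(z-z_0)/\delta(z_0)$. In the coordinate $t$, the coefficients of \eqref{ode} are
\[
\delta(z_0)^je_j=Q_j(t)\prod_{a\in\Sigma}(1-\beta_at)^{-r},\qquad|\beta_a|\le1 .
\]
The polynomials $Q_j$ have bounded degree and are bounded on $|t|\le1/2$, so their coefficients are bounded. Hence the parameter $\lambda=(\beta_a,Q_j)$ lies in a fixed compact polydisc $\Lambda$. The fundamental solution normalized at $t=0$ is holomorphic in $(t,\lambda)$ near $\{|t|\le1/2\}\times\Lambda$, so it is definable on this compact set. Thus all solutions are uniformly definable on the discs $\Delta_{1/8}(z_0)$.

\smallskip\noindent\emph{Necks.} On $A_T$ put
\[
t=z-a_T,\qquad u=t/R_T^+,\qquad v=R_T^-/t,
\]
so that $u=0$ if $R_T^+=\infty$. We can write
\[
\Pi:=\prod_{a\in T}\Bigl(1-\frac{a-a_T}{t}\Bigr)\prod_{a\notin T}\Bigl(1-\frac{t}{a-a_T}\Bigr)=\prod_{a\in T}(1-\beta_av)\prod_{a\notin T}(1-\beta_au)
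\]
with $|\beta_a|\le1/2$. The function $\Pi^rt^je_j$ is a Laurent polynomial in $t$ with bounded exponents, and it is bounded on $A_T$. By Cauchy's estimates it is the sum of a polynomial in $u$ and a polynomial in $v$, both with bounded coefficients. So the vector $Y=(y,ty',\dots,t^{r-1}y^{(r-1)})$ satisfies a system
\begin{equation}\label{system}
t\,\frac{dY}{dt}=A(u,v,\lambda)\,Y .
\end{equation}
Here $\lambda$ lies in a fixed compact polydisc $\Lambda$, and $A$ belongs to a fixed finite list of matrices holomorphic near $\{|u|,|v|\le1\}\times\Lambda$.

On functions of $(u,v)$, the operator $t\,d/dt$ acts as $\vartheta=u\partial_u-v\partial_v$. Apply Proposition~\ref{normal} at each point of $\Lambda$. By compactness we obtain one $\epsilon\in(0,1/4]$ and finitely many triples $(P,J,H)$. Each triple is holomorphic, with $P$ invertible, near the product of $\{|u|,|v|\le\epsilon\}$ and a compact polydisc, and these polydiscs cover $\Lambda$. Each $H$ is constant and diagonalizable with integer eigenvalues, and
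\[
\vartheta P=AP-PJ,\qquad \vartheta J=[H,J].
\]

Suppose $A_T^\epsilon\ne\emptyset$. Choose a point of it with $t=t_0>0$, and put $\tau=t/t_0$. The second equation gives $J(t)=\tau^HJ(t_0)\tau^{-H}$ on $A_T^\epsilon$. Together with the first, it shows that
\begin{equation}\label{solution}
P(u,v,\lambda)\,\tau^H\exp(L\log\tau),\qquad L=J(t_0)-H,
\end{equation}
is a fundamental solution of \eqref{system}.

The matrix $L$ is bounded, and $e^{2\pi iL}$ represents the monodromy of $E_f$ around the neck. By (M3), every eigenvalue $\beta$ of $L$ satisfies
\[
2\pi|\Ima\beta|\le K/\log(R_T^+/R_T^-),
\]
where the right side is $0$ if the ratio is infinite. Hence
\[
\Ima(\beta\log\tau)=\Reel\beta\,\arg\tau+\Ima\beta\,\log|\tau|
\]
is bounded on the slit neck $A_T^\epsilon\cap\{|\arg\tau|<\pi\}$. The principal logarithm is definable. By Lemma~\ref{exp}, the matrices \eqref{solution} are therefore uniformly definable on the slit necks, and so are all solutions of \eqref{ode}.

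\smallskip
By Lemma~\ref{necks}(2), the slit necks and a bounded number of discs $\Delta_{1/8}(z_i)$ have dense union in $\CC$. Lemma~\ref{patch} now shows that (c) implies (a). This completes the proof of Theorem~\ref{criterion}. \qed

\section{Uniform definability of period maps}

\subsection{Variations on the punctured plane}

\begin{prop}\label{plucker}
For all $m$ and $r$ there is a $K$ with the following property. Let $\VV$ be a pure or mixed variation of rank $r$ on $X=\CC\setminus\Sigma$, where $2\le|\Sigma|\le m$. Let $F^p\ne0$ have rank $k$. Then the line bundle $\det F^p\subset\bigwedge^k\VV$ has a nowhere vanishing holomorphic section whose coordinates in any flat frame are $K$-moderate.
\end{prop}

\begin{proof}
Here bounded constants depend only on $m$ and $r$. Let $\omega|dz|$ be the hyperbolic metric of $X$. It satisfies $\omega\le2/\delta$ and has area $2\pi(|\Sigma|-1)$.

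We recall the basic facts about a pure variation with its Hodge metric (see \cite{GS}, and \cite{Del,SS} for complex coefficients). The connection $\nabla$ differs from a unitary connection by $\theta+\theta^*$, where $\theta$ is the Higgs field. The curvature of $\Gr_F\VV$ is $-[\theta,\theta^*]$. The Schwarz lemma gives $|\theta(\partial_z)|\ll\omega$. We apply these facts to $\Gr^W\VV$, with $W$ trivial in the pure case.

Parallel transport in $\Gr^W\VV$ along a path of hyperbolic length $l$ has Hodge norm at most $e^{Cl}$. The monodromies of $\VV$ and $\Gr^W\VV$ have the same eigenvalues. So the eigenvalues $\zeta$ on $\bigwedge^k\VV$ of a loop $\gamma$ of hyperbolic length $l$ satisfy $\bigl|\log|\zeta|\bigr|\ll l$. We always have $l\le2\ell(\gamma)$. For the central circle of an annulus $\{R^-<|z-a|<R^+\}\subset X$, comparison with the hyperbolic metric of the annulus gives $l\le2\pi^2/\log(R^+/R^-)$. If $f$ is a flat coordinate of a section of $\bigwedge^k\VV$, then $E_f$ is a subquotient of the dual representation. Hence $f$ satisfies (M2) and (M3) with a bounded $K$.

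It remains to find a section satisfying (M1). We have an isomorphism
\[
\gr:\det F^p\xrightarrow{\ \sim\ }\bigotimes_w\det F^p\Gr^W_w\VV\ \subset\ \Gr^W\!\bigwedge\nolimits^k\VV .
\]
Since $X$ is an open Riemann surface, $\det F^p$ has a nowhere vanishing holomorphic section $s_0$. Let $\phi$ be the Laplacian of $\log|\gr s_0|$, for the Hodge norm. The curvature formula gives $|\phi|\ll\omega^2$. Hence $|\phi|\ll\delta^{-2}$ and $\int|\phi|\,dA\ll1$.

By Lemma~\ref{potential} there is a function $\psi$ with $|d\psi|\ll1/\delta$ such that $\log|\gr s_0|-\psi$ is harmonic. Choose $\alpha_a\in[0,1)$ so that $2\pi\alpha_a$ is congruent modulo $2\pi\ZZ$ to the period of its harmonic conjugate around $a\in\Sigma$. Then
\[
\log|\gr s_0|-\psi=\log|g|+\sum_{a\in\Sigma}\alpha_a\log|z-a|
\]
for a nowhere vanishing holomorphic function $g$ on $X$. Put $s=s_0/g$. The gradient of $\log|\gr s|$ is $\ll1/\delta$, so $|\gr s|=O(|t|^{-C})$ at the punctures. Since the Hodge metric is Lipschitz, the flat coordinates of $\gr s$ are $O(|t|^{-C'})$ on sectors, with $C'$ bounded. In the pure case $s=\gr s$ and we are done.

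In the mixed case, the condition at infinity provides, near each puncture, a generator $\bar s$ of the extension of $\det F^p$ such that $\gr\bar s$ does not vanish at the puncture. Therefore $|s|=O(|\gr s|)$, when both are measured in a frame of Deligne's extension compatible with $W$. On a sector, the matrix relating this frame of $\VV$ to a flat frame is $O(|t|^{-1})$, and so is its inverse. The flat coordinates of $s$ are thus $O(|t|^{-C'-2k})$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
First consider variations of bounded rank on $\CC\setminus\Sigma$, with $|\Sigma|$ bounded. We may assume $|\Sigma|\ge2$. The flat coordinates of the section in Proposition~\ref{plucker} are Pl\"ucker coordinates of $F^p$. They have rank at most $2^r$ and no common zero. By Theorem~\ref{criterion} they are uniformly tame, and hence so are the period maps. By Lemma~\ref{lines}, the same holds for variations of bounded rank on complements of hypersurfaces of bounded degree in $\CC^n$.

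For a general family we use noetherian induction on $B$. We may thus assume that $B$ is reduced and irreducible, and shrink it. Choose a transcendence basis of $\CC(\cS)$ over $\CC(B)$. After shrinking $B$, it gives a Zariski open set $\cS'\subset\cS$, dense in every fiber, and a finite \'etale $B$-morphism
\[
q:\cS'\longrightarrow(\CC^n\times B)\setminus\mathcal H,
\]
where $\mathcal H$ is a family of hypersurfaces.

If $\VV$ is a variation of rank $r$ on $S_b$, then $q_*(\VV|_{S'_b})$ is a variation of rank $r\deg q$ on $\CC^n\setminus\mathcal H_b$. In the mixed case the condition at infinity is preserved, because direct image under a finite map of smooth curves is exact and takes Deligne's extension to Deligne's extension.

Cover $\CC^n\setminus\mathcal H_b$ by a bounded number of contractible, uniformly semi-algebraic open sets $\Omega$. On $\Omega$, the direct image is the direct sum of the restrictions of $\VV$ to the sheets of $q^{-1}(\Omega)$. So any branch of a period map of $\VV$ on a sheet is the composite of $q$ with one summand of a branch of a period map of the direct image. These branches are uniformly definable by the first paragraph. The sheets have dense union in $S_b$, and Lemma~\ref{patch} finishes the proof. \qed

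\subsection{Proof of Theorem~\ref{moduli}}\label{proofmoduli}
For a marked variation $(b,\rho,\Phi)$, put $\varphi_i=\Phi|_{U_i}\circ\tau_b^{-1}$. By Theorem~\ref{main}, all these maps lie in one definable family $\cG$.

Each of the finitely many components $O$ of the sets $U_i\cap U_j$ determines an element $\gamma_{ij,O}\in\pi_1(S_0)$, which carries the lift of $O$ in $U_j$ to its lift in $U_i$. Consider a tuple $(b,\rho,(\varphi_i))$ with $b\in B'$, with $\rho$ in the semi-algebraic set $\Hom(\pi_1(S_0),G)$, and with $\varphi_i\in\cG$. It comes from a marked variation, necessarily unique, if and only if:
\begin{itemize}
\item each $\varphi_i$ is a holomorphic horizontal map from $\tau_b(U_i)$ to $D$;
\item $\varphi_i=\rho(\gamma_{ij,O})\varphi_j$ on $\tau_b(O)$ for all $i$, $j$ and $O$.
\end{itemize}
These are first-order conditions on $b$, $\rho$ and the parameters of the $\varphi_i$, so they cut out a definable set. The relation ``defines the same tuple'' is a definable equivalence relation on it. By definable choice \cite[Ch.~6]{VDD}, this relation has a definable set of representatives $\cM$, which has the required properties. \qed

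\section{Hodge loci and arithmetic quotients: proof of Corollary~\ref{cor}}

The set in (1) is the image of $\cM$ under $\mu\mapsto(b_\mu,\rho_\mu)$. Its fibers over $\Hom(\pi_1(S_0),G)$ form a definable family, so they have a bounded number of components.

The sets in (2) are uniformly definable by Theorem~\ref{main}. A definable family contains only finitely many homeomorphism types \cite[Ch.~9]{VDD}.

For (3), the adjoint representation embeds $D_0$ semi-algebraically in a period domain, and the lift of a period map $S_b\to\Gamma\backslash D_0$ becomes the period map of a pure variation. Its branches on the $\tau_b(U_i)$ therefore lie in a definable family $\cG$. The projection $\pi:\mathfrak F\to\Gamma\backslash D_0$ is definable by \cite[Theor.~1.1(1)]{BKT}. As in the erratum to that paper, Siegel sets are taken for the maximal compact subgroup containing the isotropy group.

The maps in (3) are exactly those glued from tuples $(\varphi_i)$ in $\cG$ such that each $\varphi_i:\tau_b(U_i)\to\mathfrak F$ is holomorphic and horizontal, and $\pi\varphi_i=\pi\varphi_j$ on overlaps. As in \S\ref{proofmoduli}, these are first-order conditions. \qed

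\appendix

\section{A normal form on degenerating annuli}

Let $\vartheta=u\partial_u-v\partial_v$.

\begin{prop}\label{normal}
Let $A(u,v,\lambda)$ be an $r\times r$ matrix which is holomorphic near $(0,0,\lambda_0)$. There are matrices $P$ and $J$ holomorphic near that point, with $P$ invertible, and a constant diagonalizable matrix $H$ with integer eigenvalues, such that
\[
\vartheta P=AP-PJ,\qquad\vartheta J=[H,J].
\]
\end{prop}

\begin{proof}
Let $A_0=A(0,0,\lambda_0)$. For $k\in\ZZ$, let $\mathfrak g_k\subset M_r(\CC)$ be the generalized eigenspace of $\ad A_0$ for the eigenvalue $k$, and let $\mathfrak g_k'$ be the sum of all its other generalized eigenspaces. Let $H$ act by $\lfloor\Reel\alpha\rfloor$ on the generalized $\alpha$-eigenspace of $A_0$. Then $\ad H$ acts by $k$ on $\mathfrak g_k$.

Let $\cB$ be the Banach algebra of matrix power series $\sum c_{ij}u^iv^j$ with $\sum|c_{ij}|<\infty$. Let $\cB_0$ be the closed subspace defined by $c_{ij}\in\mathfrak g_{i-j}$. It contains $A_0$, and $\vartheta=\ad H$ on it. Let $\cB_1$ be the Banach space of series with $c_{ij}\in\mathfrak g'_{i-j}$ and $\sum(1+|i-j|)|c_{ij}|<\infty$. The continuous polynomial map
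\[
\cB\times\cB_1\times\cB_0\to\cB,\qquad
(a,p,q)\mapsto\vartheta p-(A_0+a)(1+p)+(1+p)(A_0+q),
\]
vanishes at the origin. Its differential there with respect to $(p,q)$ is
\[
(p,q)\longmapsto(\vartheta-\ad A_0)p+q .
\]
This is an isomorphism from $\cB_1\times\cB_0$ onto $\cB$, because $k-\ad A_0$ is invertible on $\mathfrak g_k'$ and its inverse has norm $O(1/(1+|k|))$. By the implicit function theorem, for small $a$ the map vanishes at a point $(a,p(a),q(a))$, where $p$ and $q$ are holomorphic in $a$ and vanish at $a=0$.

Take $a=A(\eta u,\eta v,\lambda)-A_0$, with $\eta>0$ small and $\lambda$ close to $\lambda_0$. This element of $\cB$ is small and depends holomorphically on $\lambda$. Put $P=1+p(a)$ and $J=A_0+q(a)$. Since $\vartheta$ commutes with the rescaling by $\eta$, undoing the rescaling gives the required matrices.
\end{proof}

\end{document}
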